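\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\renewcommand{\phi}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\hyp}{\operatorname{H}}
\newcommand{\Co}{\operatorname{Co}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Cdim}{\operatorname{Confdim}}
\newcommand{\di}{\partial_{\infty}}
\newcommand{\sm}{\setminus}
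\newcommand{\sub}{\subset}

\begin{document}

\title{Conformal dimension and stable embeddings\\ of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\ge1$ we determine the hyperbolic groups $\Ga$ that embed
quasi-isometrically into $\hyp^{n+1}\times\R^d$ for some $d$. Such an embedding
exists if and only if either the conformal dimension of $\di\Ga$ is less than $n$,
or $\Ga$ acts properly and cocompactly on $\hyp^{n+1}$. The answer is the same for
coarse embeddings and for regular maps, and it does not change if $\R^d$ is replaced
by an arbitrary space of subexponential growth. For example, the complex hyperbolic
plane embeds into $\hyp^6\times\R^d$ for some $d$, but into $\hyp^5\times\R^d$ for no
$d$. There are also hyperbolic groups that embed quasi-isometrically into
$\hyp^3\times\R^d$ and admit no coarse embedding into $\hyp^3$.
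\end{abstract}

\section{Introduction}

Given a hyperbolic group $\Ga$ and an integer $n\ge1$, one may ask whether $\Ga$
embeds quasi-isometrically into $\hyp^{n+1}\times\R^d$ for some $d$. Here
$\hyp^{n+1}$ is the real hyperbolic space. For large $n$ it does, even with $d=0$
\cite{BoS}. For a given $n$, the free Euclidean factor disables the usual
obstructions: asymptotic dimension no longer helps, and an embedding need not induce
a map of boundaries.

The case of $\hyp^3$ and $\hyp^2\times\R^d$ led Buyalo and Schroeder \cite{BS} to the
subexponential corank, and to their proof of Gromov's conjectures on hyperbolic rank.
Their method gives the necessary condition $\dim\di\Ga\le n$. Hume, Mackay and
Tessera \cite{HMT1} obtained the stronger condition $\Cdim\di\Ga\le n$, where $\Cdim$
is the Ahlfors regular conformal dimension. They assume that this dimension exceeds
$1$ and is attained by a metric with a $1$-Poincar\'e inequality. See \cite{Pa2} for
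an earlier result with $d=0$. In the other direction, the embeddings of \cite{BoS}
come from Assouad's theorem \cite{As}, which requires a target of much larger
dimension. In this paper we find a condition that is both necessary and sufficient.

A map $f$ is {\it coarsely Lipschitz} if
$\dist(f(x),f(x'))\le L\dist(x,x')+L$ for some $L$. It is {\it regular}
\cite{BST} if, in addition, the preimage of each unit ball is covered by a bounded
number of unit balls. Quasi-isometric and coarse embeddings of finitely generated
groups are regular. A metric space has {\it subexponential growth} if every ball of
radius $s$ in it is covered by $e^{o(s)}$ unit balls, uniformly in the center. Our
main result is the following.

\begin{Thm}\label{Thm:main}
Let $\Ga$ be a hyperbolic group and $n\ge1$ an integer. The following are equivalent.
\begin{itemize}
\item[(a)] $\Ga$ embeds quasi-isometrically into $\hyp^{n+1}\times\R^d$ for some $d$.
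\item[(b)] There is a regular map $\Ga\to\hyp^{n+1}$.
\item[(c)] There is a regular map $\Ga\to\hyp^{n+1}\times D$ for some metric space
$D$ of subexponential growth.
\item[(d)] Either $\Cdim\di\Ga<n$, or $\Ga$ acts properly and cocompactly by
isometries on $\hyp^{n+1}$.
\end{itemize}
\end{Thm}

No assumption is made on the topology of $\di\Ga$, and the conformal dimension need
not be attained. The two main points are the existence of an embedding as soon as
$\Cdim\di\Ga<n$, and the rigidity when $\Cdim\di\Ga=n$.

\begin{Cor}\label{Cor:examples}
(1) A rank one symmetric space $X$ of noncompact type embeds quasi-isometrically, or
coarsely, into $\hyp^{n+1}\times\R^d$ for some $d$ if and only if $\Cdim\di X<n$ or
$X=\hyp^{n+1}$.

(2) A hyperbolic group has a regular map to $\hyp^2\times D$, for some $D$ of
subexponential growth, if and only if it is virtually free or virtually a closed
surface group.

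(3) Let $X$ be a product of real hyperbolic spaces. Every hyperbolic group with
$\Cdim\di\Ga<\dim X-\rank X$ embeds quasi-isometrically into $X\times\R^d$ for some
$d$.
\end{Cor}

For instance, suppose that the quaternionic hyperbolic plane embeds into
$\hyp^m\times\R^d$. Then \cite{BS} gives $m\ge8$ and \cite{HMT1} gives $m\ge11$. By
(1), the least possible $m$ is $12$.

It is asked in \cite{Be} and in \cite[Problem~1.1]{HMT2}, mainly for products of
symmetric spaces and trees, whether an additional Euclidean or subexponential factor
in the target can make an impossible embedding possible. For maps from hyperbolic
groups to real hyperbolic spaces, the equivalence of (b) and (c) says that such a
factor never helps for regular maps. For coarse embeddings it does help.

\begin{Cor}\label{Cor:helps}
There is a hyperbolic group that embeds quasi-isometrically into
$\hyp^3\times\R^d$ for some $d$ and has no coarse embedding into $\hyp^3$.
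\end{Cor}

\begin{Rem}
The number $d$ in our construction depends on $\Ga$ and $n$. We do not determine its
least value.
\end{Rem}

We finish the Introduction with the idea of the proof. If $\Cdim\di\Ga<n$, the
boundary may not fit into $\R^n$ topologically, but there is enough room to fold it
into $\R^n$ with a bounded number of sheets at every scale. A random construction does
this and gives (b). The sheets are then pulled apart in the Euclidean factor, at
linear speed, starting from the scale at which they first overlap.

Conversely, a map as in (c) assigns a new radius $\rho$ to every ball in $\di\Ga$,
namely the size of the shadow of the corresponding point of $\hyp^{n+1}$. Put
$Q=\Cdim\di\Ga$ and assume $Q\ge n$. The sums of $\rho^Q$ over partitions of the
boundary cannot be small, by the minimality of $Q$. They also cannot grow
exponentially, because $\hyp^{n+1}$ has no room for that. Hence they are almost
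constant on some long range of scales. Blowing up such ranges, we obtain a metric
that attains the conformal dimension, together with a Lipschitz map whose image is
$Q$-dimensional and lies in an $n$-plane or an $n$-sphere. Theorems of Bonk--Kleiner,
Cheeger and G.~C.~David then identify the group.

\section{Subexponential maps}\label{Sect:prelim}

\subsection{Preliminaries}

Balls are closed, and products carry the maximum metric. In a boundary-like space $Z$
we write $|zz'|$ for the distance and $B(z,r)$ for balls. In other spaces we write
$\dist$ and $B_s(x)$. The letters $C$, $c$ denote positive constants that depend only
on the fixed data and may change from line to line. Numbered constants keep their
values. We write $A\asymp A'$ if $cA\le A'\le CA$.

Let $\Ga$ be a non-elementary hyperbolic group. With a visual metric, $\di\Ga$ is
compact and Ahlfors regular, hence doubling and uniformly perfect. The number
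$\Cdim\di\Ga$ \cite{Pa1} is the infimum of all $q$ such that $\di\Ga$ is
quasisymmetric to an Ahlfors $q$-regular space. For elementary groups we set it equal
to $0$. Theorem~\ref{Thm:main} is trivial for them, and from now on $\Ga$ is
non-elementary.

The {\it cone} over a metric space $Z$ is $\Co(Z)=Z\times(0,\infty)$ with the metric
$$\dist\bigl((z,r),(z',r')\bigr)=2\log\frac{|zz'|+\max\{r,r'\}}{\sqrt{rr'}}.$$
The cone $\Co(\R^n)$ is quasi-isometric to $\hyp^{n+1}$, by the upper half-space
model. Let $Z=\di\Ga$ carry any metric of diameter $1$ that is quasisymmetric to a
visual one. Then $Z\times(0,1]\sub\Co(Z)$ is quasi-isometric to $\Ga$
\cite[sect.~7, 8]{BoS}.

We think of $x=(z,r)$ as the ball with {\it center} $z$ and {\it radius} $r$, and we
put $\la x=(z,\la r)$. For $x'=(z',r')$ we write
$$x'\prec x\quad\text{if}\quad|zz'|\le r\ \text{ and }\ r'\le r.$$
We say that $x$ and $x'$ {\it touch} if $|zz'|\le r+r'$. A finite family in $\Co(Z)$
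is {\it connected} if the graph of this relation on it is connected.

\subsection{Definition of subexponential maps}

The following notion is modeled on the subexponential partitions of \cite{BS}. A
coarsely Lipschitz map $f:X\to\hyp^{n+1}$ is {\it subexponential} if there is a
nondecreasing function $m(s)=e^{o(s)}$ such that every set
$$B_s(x)\cap f^{-1}(B_1(b)),\qquad x\in X,\ b\in\hyp^{n+1},\ s\ge1,$$
is covered by $m(s)$ unit balls.

\begin{Lem}\label{Lem:reduction}
Suppose that (c) holds, and let $Z=\di\Ga$ have a visual metric of diameter $1$. Then
there is a subexponential map $\Co(Z)\to\hyp^{n+1}$.
\end{Lem}

\begin{proof}
Let $(f,f'):\Ga\to\hyp^{n+1}\times D$ be regular. The set $f'(B_s(x))$ is covered by
$e^{o(s)}$ unit balls $B$, and the preimage of each $B_1(b)\times B$ has bounded
cardinality. So $f$ is subexponential. Composing with a quasi-isometry, we get a
subexponential map on $Z\times(0,1]$. Extend it by $f(z,r)=f(z,1)$ for $r\ge1$. The
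extension is subexponential, because the part of an $s$-ball lying in
$Z\times[1,\infty)$ is covered by $Cs$ unit balls.
\end{proof}

\subsection{Properties of the boundary}\label{Sect:properties}

Let $Z=\di\Ga$ have a visual metric of diameter $1$. We need three known facts.

\medskip
(1) {\it Self-similarity} (compare \cite[sect.~3]{BoK}). There is $L_0\ge1$ such that
for all $z,z^*\in Z$, $0<r\le1$ and $0<r^*\le1/12$ there is a map
$\iota:B(z^*,3r^*)\to B(z,r)$ with
\begin{equation}\label{eq:similar}
L_0^{-1}|uv|\le\frac{r^*}{r}\,|\iota(u)\iota(v)|\le L_0|uv|.
\end{equation}
Indeed, moving the base point along the ray to $z$ gives $g\in\Ga$ with
$$|g(u)g(v)|\asymp\frac{r\,|uv|}{(|uz|+r)(|vz|+r)}.$$
Let $g^*$ be the corresponding element for $(z^*,r^*)$. By this formula, there is a
uniform $c>0$ such that $gB(z,r)$ contains a ball of radius $c$ and
$g^*B(z^*,3r^*)$ misses a ball of radius $c$. Pairs of fixed points of elements of
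infinite order are dense in $Z\times Z$. So there is a finite subset of $\Ga$ that
contains, for any two $c$-balls, an element $h$ mapping the complement of the first
ball into the second. These elements are uniformly bi-Lipschitz, and we take
$\iota=g^{-1}hg^*$.

\medskip
(2) {\it Cubes} \cite{HyK}. There are $\beta,\kappa\in(0,1)$ and finite Borel
partitions $\cD_k$, $k\ge0$, of $Z$, each refining the previous one, with the
following property. Every $y\in\cD_k$ has a center $z_y$ such that
$$B(z_y,\kappa r_y)\sub y\sub B(z_y,r_y),\qquad r_y=\beta^k.$$
We call $y$ a {\it cube} of {\it level} $k$, and we regard the level as part of the
data of a cube. We put $x_y=(z_y,r_y)\in\Co(Z)$.

\medskip
(3) {\it Combinatorial modulus}. For each $s>0$ fix a maximal $s$-separated set
$Z(s)\sub Z$. An {\it $s$-path} is a finite sequence in $Z(s)$ whose consecutive terms
are at distance at most $\Lambda s$, where $\Lambda$ is a fixed large constant. For
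$p>0$, let $\Mod_p(z,r,s)$ be the minimum of $\sum_u\si(u)^p$ over all
$\si:Z(s)\to[0,\infty)$ such that the sum of $\si$ over the set of points of every
$s$-path from $B(z,r)$ to $Z\sm B(z,2r)$ is at least $1$. Put
$$M_p(\de)=\sup\{\Mod_p(z,r,\de r):\ z\in Z,\ 0<r\le1/12\}.$$
By doubling, $M_p$ is bounded on compact subsets of $(0,\infty)$. The conformal
dimension of a compact, doubling, uniformly perfect space is the critical exponent of
this modulus. This is a theorem of Keith--Kleiner and Carrasco Piaggio \cite{CP}. We
use one half of it:
\begin{equation}\label{eq:CP}
\text{if }M_p(\de)\to0\text{ as }\de\to0,\text{ then }\Cdim Z\le p.
\end{equation}
Restricting to $r\le1/12$ is harmless, since a path across a large annulus crosses one
of finitely many fixed small annuli.

\section{Embeddings below the critical dimension}\label{Sect:embedding}

Here we prove that (d) implies (a) and (b). For a compact space $Z$ and $j\ge0$, let
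$Z_j$ be a maximal $2^{-j}$-separated subset.

\subsection{Folding the boundary into $\R^n$}

The next statement is a version of Assouad's theorem in which injectivity is replaced
by regularity in the sense of David and Semmes \cite{DS}. In return, the dimension of
the target is sharp. The Lov\'asz local lemma was used for Assouad embeddings in
\cite{NN}. The moment estimate below imitates the local nondeterminism of Gaussian
fields \cite{Pi}.

\begin{Prop}\label{Prop:fold}
Let $Z$ be compact and Ahlfors $q$-regular, of diameter $1$, and let $q/n<\al<1$.
There is an $\al$-H\"older map $\phi:Z\to\R^n$ such that the preimage of each ball of
radius $r^\al$ is covered by a bounded number of balls of radius $r$.
\end{Prop}

\begin{proof}
For $l\ge1$ and $w\in Z_l$ put $\chi_{l,w}(z)=\min\{1,\max\{0,2-2^l|zw|\}\}$. We shall
choose vectors $v_{l,w}$ in the unit ball of $\R^n$ and set
$$\phi_j=\sum_{l=1}^j2^{-l\al}\sum_{w\in Z_l}\chi_{l,w}\,v_{l,w},\qquad
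\phi=\lim_{j\to\infty}\phi_j.$$
The $l$-th term is bounded by $C2^{-l\al}$ and is $C2^{l(1-\al)}$-Lipschitz. So there
is $C_1\ge1$ such that, for every choice of the vectors,
\begin{equation}\label{eq:holder}
|\phi_j(z)-\phi_j(z')|\le C_1|zz'|^\al,\qquad
|\phi_{j'}-\phi_j|\le C_12^{-j\al}\quad(j'\ge j).
\end{equation}
Let $\ga=\al n-q>0$, and fix an integer $t$ with $\ga t>\al n$. Let $S$ be a large
integer and $K=\lceil2^{\ga S}\rceil$. In the inductive step below, the constants $C$
do not depend on $S$, $t$ or $j$. We arrange the following for all multiples $j$ of
$S$.
\begin{itemize}
\item[$(*_j)$] For every $\xi\in\R^n$, the set
$Z_j(\xi)=\{u\in Z_j:|\phi_j(u)-\xi|\le3C_12^{-j\al}\}$ has at most $K$ elements.
\end{itemize}
This suffices. Given $r\le1$, take such a $j$ with $r\le2^{-j}<2^Sr$. If
$|\phi(z)-\xi|\le r^\al$, then by \eqref{eq:holder} the point $z$ is within $2^{-j}$
of $Z_j(\xi)$. So all such $z$ are covered by $CK2^{qS}$ balls of radius $r$.

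Condition $(*_0)$ holds for large $S$. Assume $(*_j)$ and put $j'=j+S$. Choose the
$v_{l,w}$ with $j<l\le j'$ independently and uniformly at random. Let $\Xi$ be a
maximal $2^{-j'\al}$-separated subset of $\R^n$. For $\xi\in\Xi$ put
$$N_\xi=\{u\in Z_{j'}:|\phi_{j'}(u)-\xi|\le4C_12^{-j'\al}\},$$
and let $E_\xi$ be the event $\#N_\xi>K$. If no $E_\xi$ occurs, then $(*_{j'})$ holds.

Assume $2^{\al S}\ge4$. By \eqref{eq:holder}, $N_\xi$ is always contained in the set
$Y_\xi$ of points of $Z_{j'}$ within $2^{-j}$ of $Z_j(\xi)$. This set is not random,
and $\#Y_\xi\le CK2^{qS}$. Hence $E_\xi$ depends only on the vectors $v_{l,w}$ with
$w$ within $2\cdot2^{-j}$ of $Z_j(\xi)$, and only finitely many $E_\xi$ are nonempty.
If $E_\xi$ and $E_{\xi'}$ share a vector, then $|\xi-\xi'|\le C2^{-j\al}$. So each
event shares vectors with at most $C2^{\al nS}$ others.

Let $u_1,\dots,u_t\in Y_\xi$ be distinct, and put
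$d_i=\min\{2^{-j},|u_iu_1|,\dots,|u_iu_{i-1}|\}$. We claim that
\begin{equation}\label{eq:tuple}
\mathbb P(u_1,\dots,u_t\in N_\xi)\le\prod_{i=1}^tC\,(2^{-j'}/d_i)^{\al n}.
\end{equation}
Indices with $d_i<4\cdot2^{-j'}$ can be ignored. For any other $i$, let $l$ be the
least integer with $4\cdot2^{-l}\le d_i$. Then $j<l\le j'$. Choose $w\in Z_l$ with
$|wu_i|\le2^{-l}$. The function $\chi_{l,w}$ equals $1$ at $u_i$ and vanishes at
$u_1,\dots,u_{i-1}$. In particular, the vectors $v_{l,w}$ attached in this way to
different $i$ are different variables. Fix all other vectors, and reveal the attached
ones in the order of $i$. At step $i$, the value $\phi_{j'}(u_i)$ is uniformly
distributed in a ball of radius $2^{-l\al}\asymp d_i^\al$, and later steps do not
change it. This proves \eqref{eq:tuple}.

Fix $u_1,\dots,u_{i-1}$ and sum the $i$-th factor over $u_i$. The points with
$d_i=2^{-j}$ contribute at most $CK2^{qS}2^{-\al nS}\le C$. Among the others, at most
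$Ct2^{qk}$ have $2^k\le2^{j'}d_i<2^{k+1}$. So they contribute at most
$Ct\sum_k2^{-\ga k}\le Ct$. Thus the expected number of ordered $t$-tuples of distinct
points of $N_\xi$ is at most $(Ct)^t$, and
$$\mathbb P(E_\xi)\le\bigl(Ct/(K-t)\bigr)^t.$$
The local lemma \cite[Ch.~5]{AS} says that finitely many events of probability at most
$P$, each sharing variables with at most $\Delta$ others, can all be avoided if
$eP(\Delta+1)\le1$. Since $\ga t>\al n$, this condition holds for large $S$,
independently of $j$.
\end{proof}

\subsection{Separating the sheets}

\begin{Prop}\label{Prop:separate}
Let $Z$ be a compact doubling space of diameter $1$. Let $\phi:Z\to\R^n$ be a
$1$-Lipschitz map such that the preimage of each ball of radius $r$ is covered by a
bounded number of balls of radius $r$. Then $f(z,r)=(\phi(z),r)$ is a regular map
$\Co(Z)\to\Co(\R^n)$. Moreover, there are $d$ and $g:\Co(Z)\to\R^d$ such that $(f,g)$
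is a quasi-isometric embedding.
\end{Prop}

\begin{proof}
The first assertion is immediate from the formula for the metric. An {\it index} of
{\it level} $j$ is a triple $i=(j,u,u')$ with $u,u'\in Z_j$ and
$14\le2^j|uu'|\le34$. For such an index put
$$a_i(z)=\max\{0,2^{1-j}-|zu|\},\qquad
b_i(z)=\dist\bigl(\phi(z),\phi(B(u',2^{-j}))\bigr),$$
$$g_i(z,r)=\log\Bigl(1+\frac{a_i(z)}{b_i(z)+r}\Bigr).$$
The functions $a_i$ and $b_i$ are $1$-Lipschitz. We say that $i$ is {\it active} at
$(w,\tau)\in\Co(Z)$ if $\tau\le2^{-j}$ and, for one of the two orderings $(v,v')$ of
$u,u'$,
$$|wv|\le3\cdot2^{-j}\quad\text{and}\quad
\dist\bigl(\phi(w),\phi(B(v',2^{-j}))\bigr)\le\tau.$$

(1) {\it Given $(z,\tau)$, at most $C$ indices are active at points $(w,\tau)$ with
$|wz|\le40\tau$.} By doubling, each level contributes at most $C$ such indices. So we
only need to bound the number of contributing levels with $2^{-j}>100\tau$. For each
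of them there is a point $w'$ with $|\phi(w')-\phi(z)|\le41\tau$ and
$9\le2^j|zw'|\le39$. All these points lie in $C$ balls of radius $\tau$, and each of
these balls serves at most $C$ levels.

\smallskip
(2) {\it For every $(z,r)$ we have}
\begin{equation}\label{eq:sums}
\sum_{i:\ 2^{-j}<r}g_i(z,r)\le C,\qquad
\sum_{i:\ 2^{-j}\ge r,\ |zu|\le3\cdot2^{-j}}\frac r{b_i(z)+r}\le C.
\end{equation}
In the first sum, each level has at most $C$ nonzero terms, and each of them is at most
$2^{1-j}/r$. In the second sum, at most $C(k+1)$ terms have $b_i(z)\le2^kr$. Indeed,
those with $2^{-j}\ge2^kr$ are active at $(z,2^kr)$, and the others belong to at most
$k$ levels. Both bounds follow.

\smallskip
(3) {\it The map $(g_i)_i:\Co(Z)\to\ell^1$ is coarsely Lipschitz.} Consider a step from
$(z,r)$ to $(\tilde z,r)$ with $|z\tilde z|\le r$, or to $(z,\tilde r)$ with
$r/2\le\tilde r\le r$. Since $g_i=\log(a_i+b_i+r)-\log(b_i+r)$, such a step changes
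$g_i$ by at most $Cr/(b_i(z)+r)$. If $2^{-j}\ge r$, it changes $g_i$ only when
$|zu|\le3\cdot2^{-j}$. By \eqref{eq:sums}, the sum of all changes is at most $C$. Any
two points $x,x'$ are joined by at most $C(\dist(x,x')+1)$ such steps or their
reverses.

\smallskip
(4) {\it Definition of $g$.} Let $i_1$ and $i_2=(j_2,u_2,u_2')$ be distinct indices,
where the level of $i_1$ is at most $j_2$. They {\it conflict} if $i_1$ is active at
some point $(w,2^{-j_2})$ with $|wu_2|\le40\cdot2^{-j_2}$. By (1) and doubling, each
index conflicts with a bounded number of indices of the same or a smaller level.
Coloring greedily, level by level, we color all indices with finitely many colors
$1,\dots,d$ so that conflicting indices get different colors. Let the $k$-th
coordinate of $g$ be the sum of the $g_i$ of color $k$. By (3), $g$ is coarsely
Lipschitz.

\smallskip
(5) {\it If $z\ne z'$ and $|\phi(z)-\phi(z')|\le s$, then}
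\begin{equation}\label{eq:separation}
|g(z,s)-g(z',s)|\ge\log(|zz'|/s)-C.
\end{equation}
Choose $j$ with $16\le2^j|zz'|<32$. We may assume that $s\le2^{-j}$. Choose
$u,u'\in Z_j$ within $2^{-j}$ of $z,z'$ respectively. Then $i=(j,u,u')$ is an index,
and
$$g_i(z,s)\ge\log\frac{2^{-j}}{2s},\qquad g_i(z',s)=0.$$
It remains to bound from above the sum of the differences
$g_{i'}(z',s)-g_{i'}(z,s)$ over the other indices $i'$ of the same color. We may assume
that $a_{i'}(z')>0$. Let $j'$ be the level of $i'$.

The indices with $2^{-j'}<s$ contribute at most $C$, by \eqref{eq:sums}. The case
$s\le2^{-j'}\le2^{-j}$ does not occur, because then $i$ is active at $(z',2^{-j'})$
and conflicts with $i'$. Finally, let $j'<j$. Since $|z'u|\le35\cdot2^{-j}$ and there
is no conflict, $i'$ is not active at $(z',2^{-j})$. Hence $b_{i'}(z')>2^{-j}$. Between
$z$ and $z'$, the function $a_{i'}$ changes by at most $32\cdot2^{-j}$ and $b_{i'}$
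changes by at most $s$. Therefore
$$g_{i'}(z',s)-g_{i'}(z,s)\le\frac{34\cdot2^{-j}}{b_{i'}(z')}
\le\frac{68\cdot2^{-j}}{b_{i'}(z')+2^{-j}}.$$
These terms add up to at most $C$, by \eqref{eq:sums} at the point $(z',2^{-j})$. This
proves \eqref{eq:separation}.

\smallskip
Now let $x=(z,r)$, $x'=(z',r')$ and $s=|\phi(z)-\phi(z')|+\max\{r,r'\}$. Then
$$\dist(f(x),f(x'))=\log\frac sr+\log\frac s{r'}=\dist(x,(z,s))+\dist(x',(z',s)).$$
On the other hand, \eqref{eq:separation} gives
$\dist((z,s),(z',s))\le2|g(z,s)-g(z',s)|+C$. Since $g$ is coarsely Lipschitz, we obtain
$$\dist(x,x')\le C\bigl(\dist(f(x),f(x'))+|g(x)-g(x')|+1\bigr).\qedhere$$
\end{proof}

\begin{proof}[Proof that (d) implies (a) and (b)]
If $\Ga$ acts properly and cocompactly on $\hyp^{n+1}$, an orbit map will do.
Otherwise choose an Ahlfors $q$-regular metric on $\di\Ga$, quasisymmetric to a visual
one, with $q<n$. Let $\phi$ be given by Proposition~\ref{Prop:fold}. A multiple of
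$\phi$ satisfies the assumptions of Proposition~\ref{Prop:separate} for the metric
$|zz'|^\al$, which is again quasisymmetric to a visual metric. Restrict $f$ and $(f,g)$
to $\di\Ga\times(0,1]$.
\end{proof}

\section{Subexponential maps and conformal dimension}\label{Sect:attain}

Each of (a) and (b) implies (c). It remains to deduce (d) from (c). In this section
and the next one, $Z=\di\Ga$ has a visual metric of diameter $1$, the map
$f:\Co(Z)\to\hyp^{n+1}$ is given by Lemma~\ref{Lem:reduction}, and
$$Q:=\Cdim Z\ge n.$$
We have to show that $\Ga$ acts properly and cocompactly on $\hyp^{n+1}$.

For $o\in\hyp^{n+1}$, let $|uv|_o$ be the Euclidean distance in the Poincar\'e ball
model centered at $o$, and put $\rho_o(u)=e^{-\dist(o,u)}$. In this model, the distance
from $u$ to the boundary sphere lies between $\rho_o(u)$ and $2\rho_o(u)$. For
$b\ne o$, the hyperplane through $b$ orthogonal to the segment $ob$ bounds two closed
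half-spaces. Let $U(o,b)$ be the one that does not contain $o$. We use the following
elementary facts.
\begin{itemize}
\item[(H1)] If $\dist(u,v)\le L$, then $|uv|_o\le C(L)\rho_o(u)$.
\item[(H2)] The $|\cdot|_o$-diameter of $U(o,b)$ is at most $C\rho_o(b)$.
\item[(H3)] For every $T$ there is $\eta>0$ with the following property. Any set of
$|\cdot|_o$-diameter at most $\eta$ that contains a point with $\rho_o\le\eta$ lies in
some $U(o,b)$ with $\dist(o,b)=T$.
\item[(H4)] If $\dist(o,b)\ge2$ and $u\in U(o,b)$, then $|ou|_b\ge1/2$.
\end{itemize}

We regard $\rho_o(f(z,r))$ as a new radius of the ball $B(z,r)$. The aim of this
section is to find long ranges of scales on which the new radii look like the radii of
a $Q$-regular metric. We do this by showing, in turn, that
\begin{itemize}
\item[(1)] only a small part of a ball can be sent into a remote half-space;
\item[(2)] the new radii satisfy the triangle inequality along chains, up to a
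constant;
\item[(3)] the sum of their $Q$-th powers over a partition of a cube is never small;
\item[(4)] on some long range of scales, their $Q$-th powers are comparable to a
measure.
\end{itemize}

\subsection{Remote half-spaces}

\begin{Lem}\label{Lem:bottleneck}
For every $\ep>0$ there is $T=T(\ep)\ge2$ with the following property. Let $x=(z,r)$
and $\dist(f(x),b)\ge T$. Then there is a countable family $v_j=(w_j,s_j)\in\Co(Z)$
with $\sum_js_j\le\ep r$ such that every $x'\prec x$ with $f(x')\in U(f(x),b)$
satisfies $x'\prec v_j$ for some $j$.
\end{Lem}

\begin{proof}
Let $x'=(z',r')$ be such a point. Put $x_k=(z',e^{-k}r)$ for $0\le k\le N$, where $N$
is the largest integer with $e^{-N}r\ge r'$. Consecutive terms of the sequence
$x,x_0,\dots,x_N,x'$ are at bounded distance. By (H1) and (H4),
$\sum_k\rho_b(f(x_k))\ge c$. Hence $\rho_b(f(x_k))\ge c(k+1)^{-2}$ for some $k$, that
is,
\begin{equation}\label{eq:near}
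\dist(b,f(x_k))\le2\log(k+1)+C.
\end{equation}
Since $\dist(f(x),f(x_k))\le C(k+1)$, this forces $k\ge cT-1$.

Fix $k$ and consider all points $(z'',e^{-k}r)\prec x$ whose images satisfy the bound
\eqref{eq:near}. They lie in $B_{k+2}(x)$, and their images lie in $C(k+1)^{2n}$ unit
balls. So they are covered by $C(k+1)^{2n}m(k+2)$ unit balls. The centers of two such
points in the same unit ball are at distance at most $2e^{-k}r$. From each of these
balls pick one such point, if there is one, and put $(z'',2e^{-k}r)$ into our family.
Doing this for all $k\ge cT-1$, we get a family with the required covering property.
The sum of its radii is at most
$$Cr\sum_{k\ge cT-1}(k+1)^{2n}m(k+2)e^{-k}.$$
The series converges, so this is at most $\ep r$ for large $T$.
\end{proof}

\subsection{Chains of balls}

\begin{Lem}\label{Lem:chain}
For every $\theta\in(0,1)$ there is $c(\theta)>0$ with the following property. Let
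$x=(z,r)$, and let $x_i=(z_i,r_i)\prec x$ be a finite connected family whose centers
form a set of diameter at least $\theta r$. Then, for every $o\in\hyp^{n+1}$,
$$\sum_i\rho_o(f(x_i))\ge c(\theta)\,\rho_o(f(x)).$$
\end{Lem}

Touching balls may have very different radii, so their images under $f$ may be far
apart. The proof avoids this difficulty by adjusting the radii.

\begin{proof}
Since $\rho_o(u)\ge\rho_o(f(x))\rho_{f(x)}(u)$, we may assume that $o=f(x)$. Put
$\rho_i=\rho_o(f(x_i))$ and $\eta=\sum_i\rho_i$. We show that $\eta$ cannot be
arbitrarily small.

Let $T=T(1/25)$. If $\eta$ is small, then $\dist(o,f(4x_i))>T$ for all $i$. Let $b_i$
be the point of the segment from $o$ to $f(4x_i)$ at distance $T$ from $f(4x_i)$.
Lemma~\ref{Lem:bottleneck}, applied to $4x_i$ and $b_i$, gives a family
$v_j=(w_j,s_j)$ with $6\sum_js_j<r_i$. So we can choose $R_i\in[r_i,2r_i]$ with
$\bigl||z_iw_j|-R_i\bigr|>3s_j$ for all $j$. We claim that, for $x'=(z',r')$,
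\begin{equation}\label{eq:sphere}
r'\le r_i\ \text{ and }\ \bigl||z_iz'|-R_i\bigr|\le2r'
\quad\Longrightarrow\quad|f(x')f(x_i)|_o\le C\rho_i.
\end{equation}
Indeed, $x'\prec4x_i$, and the choice of $R_i$ excludes $x'\prec v_j$ for every $j$.
Hence $f(x')\notin U(f(4x_i),b_i)$. So $f(x')$ lies in the opposite half-space
$U(o,b_i)$, as does $f(4x_i)$. Now (H2) and (H1) give \eqref{eq:sphere}.

The family $(z_i,R_i)$ is connected. Delete members one at a time, deleting $i$
whenever $|z_iz_j|+R_i\le R_j$ for another remaining member $j$. This preserves
connectedness. At the end, every original center lies in a ball $B(z_j,R_j)$ with $j$
remaining. Suppose that two distinct remaining members $(z_i,R_i)$ and $(z_j,R_j)$
touch, with $r_j\le r_i$. Then
$$R_i-R_j<|z_iz_j|\le R_i+R_j,$$
so $|f(x_j)f(x_i)|_o\le C\rho_i$ by \eqref{eq:sphere}. Summing along simple paths in
the family, we see that the points $f(x_i)$, for $i$ remaining, form a set of
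$|\cdot|_o$-diameter at most $C\eta$.

If $\eta$ is small enough, then by (H3) this set lies in some $U(o,b)$ with
$\dist(o,b)=T(\theta/10)$. Lemma~\ref{Lem:bottleneck}, applied to $x$ and $b$, gives a
new family $v_j=(w_j,s_j)$ with $\sum_js_j\le\theta r/10$. For each remaining $i$
choose $j$ with $x_i\prec v_j$. Then $|z_iw_j|+R_i\le3s_j$. So the chosen points $3v_j$
form a connected family whose balls contain all the original centers. These centers
therefore form a set of diameter at most $6\sum_js_j<\theta r$, a contradiction.
\end{proof}

From now on $o$ is fixed. We write $\rho(x)=\rho_o(f(x))$, and $\rho(y)=\rho(x_y)$ for
a cube $y$. Since $f$ is coarsely Lipschitz,
\begin{equation}\label{eq:harnack}
\rho(x)\le Ce^{C\dist(x,x')}\rho(x').
\end{equation}

\subsection{Partitions of a cube}

The next proof uses the submultiplicativity of the combinatorial modulus
\cite{BoK,CP}, for covers by balls of different sizes. A similar use of
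self-similarity is made in \cite{EB}.

\begin{Lem}\label{Lem:content}
There is $c_1>0$ such that $\sum_i\rho(y_i)^Q\ge c_1\rho(y)^Q$ for every finite
partition of a cube $y$ into subcubes $y_i$.
\end{Lem}

\begin{proof}
Write $r=r_y$, $r_i=r_{y_i}$, $\om_i=\rho(y_i)/\rho(y)$ and $L=L_0/\kappa$. Put
$t_i=2Lr_i/r$. Suppose that $\sum_i\om_i^Q$ is very small. By \eqref{eq:harnack}, all
the $t_i$ are then as small as we wish.

Take any $z^*\in Z$ and $r^*\le1/12$. By \eqref{eq:similar}, there is a map
$\iota:B(z^*,3r^*)\to y$ that multiplies distances by $r/r^*$, up to the factor $L$.
For each $i$ such that $y_i$ meets its image, choose $z_i^*\in\iota^{-1}(y_i)$ and put
$r_i^*=t_ir^*$. The balls $B(z_i^*,r_i^*)$ cover $B(z^*,3r^*)$.

Suppose that the points $(z_i^*,8r_i^*)$, $i\in I$, form a connected family, and that
their centers form a set of diameter at least $r^*/2$. Then the points
$17L^2x_{y_i}\prec x_y$, $i\in I$, form a connected family whose centers form a set of
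diameter at least $r/(4L)$. By Lemma~\ref{Lem:chain} and \eqref{eq:harnack},
\begin{equation}\label{eq:adm}
\sum_{i\in I}\om_i\ge c_2,
\end{equation}
where $c_2>0$ does not depend on $y$, the partition, $z^*$ or $r^*$.

Let $p>0$ and $s=\de r^*$, where $\Lambda\de\le\min_it_i$. Let $\si_i$ realize
$\Mod_p(z_i^*,r_i^*,s)$. We may assume that $\si_i$ vanishes outside
$B(z_i^*,3r_i^*)$. We claim that
$$\si=c_2^{-1}\max_i\om_i\si_i$$
is admissible for $\Mod_p(z^*,r^*,s)$.

Let $P$ be an $s$-path from $B(z^*,r^*)$ to $Z\sm B(z^*,2r^*)$. After shortening it, we
may assume that $P\sub B(z^*,3r^*)$. Consider those $i$ for which $B(z_i^*,r_i^*)$
meets $P$. Going through them in order of decreasing radius, select greedily a set $I$
such that the points $(z_i^*,3r_i^*)$, $i\in I$, pairwise do not touch. The balls
$B(z_i^*,7r_i^*)$, $i\in I$, cover $P$. The steps of $P$ are at most $\min_ir_i^*$, and
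$\diam P\ge r^*$. Hence $I$ satisfies the assumptions of \eqref{eq:adm}. For each
$i\in I$, the path $P$ meets $B(z_i^*,r_i^*)$ and leaves $B(z_i^*,2r_i^*)$, so
$\sum_P\si_i\ge1$. These functions $\si_i$ have disjoint supports. Therefore
$\sum_P\si\ge c_2^{-1}\sum_{i\in I}\om_i\ge1$, as claimed.

Taking the supremum over $z^*$ and $r^*$, we obtain
$$M_p(\de)\le\sum_i(\om_i/c_2)^p\,M_p(\de/t_i)\qquad\text{for all small }\de.$$
Suppose that $\sum_i(\om_i/c_2)^Q<1$. The sum is finite, so the same inequality holds
with some $p<Q$ in place of $Q$. Since $0<t_i<1$, iteration gives $M_p(\de)\to0$ as
$\de\to0$. By \eqref{eq:CP}, $Q\le p$, a contradiction.
\end{proof}

\subsection{A regular range of scales}

The next lemma is a finite form of the upper density theorem for Hausdorff measures.
By the {\it depth} of a subcube in a cube we mean the difference of their levels.

\begin{Lem}\label{Lem:window}
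For every $S\ge1$ there are a cube $y_S$ and a finite measure $\nu_S$ on it such that
$$c_1\rho(y)^Q\le\nu_S(y)\le2\rho(y)^Q$$
for all subcubes $y$ of depth at most $S$ in $y_S$.
\end{Lem}

\begin{proof}
The points $x_y$, $y\in\cD_k$, lie in a ball of radius $C(k+1)$, and every unit ball
contains at most $C$ of them. Their images lie in $B_{C(k+1)}(o)$. Cover this ball by
unit balls so that at most $Ce^{nj}$ centers have distance from $o$ in $[j,j+1)$, for
every $j$. Since $Q\ge n$ and $\rho\le1$, we get
$$\sum_{y\in\cD_k}\rho(y)^Q\le\sum_{y\in\cD_k}\rho(y)^n
\le C(k+1)\,m(C(k+1))=e^{o(k)}.$$
Let $J$ be a large integer and $N=JS$. There is a cube $y_0$ such that the sum of
$\rho^Q$ over its subcubes of depth $N$ is at most $2\rho(y_0)^Q$. Otherwise the sums
above would grow exponentially along the multiples of $N$.

For a subcube $y$ of depth at most $N$ in $y_0$, let $\mu(y)$ be the minimum of
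$\sum_i\rho(y_i)^Q$ over all partitions of $y$ into subcubes of depth at most $N$ in
$y_0$. The trivial partition is allowed. By Lemma~\ref{Lem:content},
$$c_1\rho(y)^Q\le\mu(y)\le\rho(y)^Q.$$
Moreover, $\mu$ is subadditive under subdivision. Let $h_j$ be the sum of $\mu$ over
the subcubes of depth $j$ in $y_0$. Then
$$c_1\rho(y_0)^Q\le h_0\le h_1\le\dots\le h_N\le2\rho(y_0)^Q.$$
So $h_{j+S}\le(1+\ep)h_j$ for some $j\le N-S$, where $\ep=2/(c_1J)$. Consequently there
is a cube $y_S$ of depth $j$ in $y_0$ such that the sum of $\mu$ over its subcubes of
depth $S$ is at most $(1+\ep)\mu(y_S)$.

Let $\nu_S$ give the mass $\mu(y)$ to the center of each subcube $y$ of depth $S$ in
$y_S$. By subadditivity, the excess $\nu_S(y)-\mu(y)$ is nonnegative for every subcube
$y$ of depth at most $S$ in $y_S$. For the same reason, the sum of the excesses at any
fixed depth is at most $\nu_S(y_S)-\mu(y_S)\le\ep\rho(y_S)^Q$. By \eqref{eq:harnack},
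$\rho(y_S)\le e^{CS}\rho(y)$. Hence, if $J$ is large enough in terms of $S$,
$$c_1\rho(y)^Q\le\mu(y)\le\nu_S(y)\le\rho(y)^Q+\ep e^{CQS}\rho(y)^Q\le2\rho(y)^Q.
\qedhere$$
\end{proof}

\section{Rigidity in the critical dimension}\label{Sect:rigidity}

We keep the assumptions of sect.~\ref{Sect:attain}. A {\it weak tangent} of $Z$ is a
pointed Gromov--Hausdorff limit of copies of $Z$ whose metrics are multiplied by
factors tending to $\infty$.

\begin{Prop}\label{Prop:limit}
There are a weak tangent $W$ of $Z$, an Ahlfors $Q$-regular metric $d_*$ on $W$ that is
quasisymmetric to the original one, and a $d_*$-Lipschitz map $\phi:W\to\R^{n+1}$ with
the following properties.
\begin{itemize}
\item[(i)] The image $\phi(W)$ lies in a hyperplane or in a round sphere.
\item[(ii)] For every $d_*$-ball $B$ of radius $R$ and every $\la\ge2$, at least
$\la^{Q-o(1)}$ balls of radius $R/\la$ are needed to cover $\phi(B)$. Here $o(1)\to0$
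as $\la\to\infty$, uniformly in $B$.
\end{itemize}
\end{Prop}

\begin{proof}
Let $y_S$ and $\nu_S$ be as in Lemma~\ref{Lem:window}. Let $z_S$ be the center of
$y_S$, and put $t_S=\beta^{S/2}r_{y_S}$ and $\rho_S=\rho(z_S,t_S)$. Take limits along a
non-principal ultrafilter. Let $W$ be the limit of the spaces $Z$, with distances
divided by $t_S$ and with base points $z_S$. It is a weak tangent. It is proper,
unbounded, doubling, and uniformly perfect at all scales.

Fix a representing sequence $(w_S)$ for every $w\in W$. Let $F$ be the map $f$ written
in the ball model centered at $o$. Define
$$\rho_\infty(w,r)=\lim\frac{\rho(w_S,rt_S)}{\rho_S},\qquad
F_\infty(w,r)=\lim\frac{F(w_S,rt_S)-F(z_S,t_S)}{\rho_S}.$$
By \eqref{eq:harnack} and (H1), these limits are finite and $\rho_\infty>0$. If
$x,x'\in\Co(W)$ are at bounded distance, then
\begin{equation}\label{eq:limit}
\rho_\infty(x)\asymp\rho_\infty(x'),\qquad
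|F_\infty(x)-F_\infty(x')|\le C\rho_\infty(x).
\end{equation}
Lemma~\ref{Lem:chain} holds for $\rho_\infty$, with other constants. To see this, lift
a finite family to $\Co(Z)$ and double all radii.

For fixed $(w,r)$ and almost all $S$, the ball $B(w_S,rt_S)$ contains a cube of
comparable radius and is covered by at most $C$ such cubes. All these cubes have depth
at most $S$ in $y_S$. So the measures $\rho_S^{-Q}\nu_S$ converge to a Radon measure
$\nu$ on $W$ with
$$\nu(B(w,r))\asymp\rho_\infty(w,r)^Q\qquad\text{for all }w\in W,\ r>0.$$
By \eqref{eq:limit}, $\nu$ is doubling. A doubling measure on a uniformly perfect space
is also reverse doubling. Hence
\begin{equation}\label{eq:power}
c\,\tau^{C}\le\frac{\rho_\infty(w,\tau r)}{\rho_\infty(w,r)}\le C\tau^{c}
\qquad(0<\tau\le1).
\end{equation}

{\it The metric.} For $w\ne w'$ put $q(w,w')=\nu(B(w,|ww'|)\cup B(w',|ww'|))^{1/Q}$.
Then $q(w,w')\asymp\rho_\infty(w,|ww'|)$. Let $d_*(w,w')$ be the infimum of
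$\sum_iq(w_i,w_{i+1})$ over all finite chains $w=w_0,\dots,w_N=w'$. We claim that
$d_*\asymp q$.

Put $r=|ww'|$, and stop a given chain at its first point with $|ww_i|\ge r$. If some
step of the shortened chain has length at least $r$, then this step alone costs at
least $c\,q(w,w')$, by doubling. Otherwise give each point the length of the next step
as a radius, and give the last point the length of the previous step. We get a connected
family of points $x_i\prec(w,2r)$ whose centers form a set of diameter at least $r$.
Lemma~\ref{Lem:chain} then gives the same lower bound. This proves the claim.

By \eqref{eq:power}, the metric $d_*$ is quasisymmetric to the metric of $W$. A
$d_*$-ball of radius $R$ lies between two concentric balls of $W$, both of measure
$\asymp R^Q$. So $d_*$ is Ahlfors $Q$-regular.

{\it The map.} By \eqref{eq:limit} and \eqref{eq:power}, the limit
$\phi(w)=\lim_{r\to0}F_\infty(w,r)$ exists, and
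$|\phi(w)-F_\infty(w,r)|\le C\rho_\infty(w,r)$. Taking $r=|ww'|$, we see that $\phi$ is
$d_*$-Lipschitz. The rescaled unit spheres $(S^n-F(z_S,t_S))/\rho_S$ pass within
distance $2$ of the origin, so they converge to a sphere or a hyperplane. The point
$F_\infty(x)$ lies within $2\rho_\infty(x)$ of this limit. This gives (i).

For (ii), let $E\sub B$ be a finite set that is $R/\la$-separated for $d_*$. Suppose
that $\phi(E)$ lies in a ball of radius $R/\la$. For each $e\in E$ choose $r_e$ with
$\rho_\infty(e,r_e)\asymp R/\la$. By \eqref{eq:power}, the points $(e,r_e)$ lie in a
ball of radius $C\log\la$ in $\Co(W)$. By regularity of $d_*$, a ball of radius $3$
contains at most $C$ of them.

For almost all $S$, the points $F(e_S,r_et_S)$ have mutual distances at most
$C\rho_SR/\la$, and their distances to the unit sphere are $\asymp\rho_SR/\la$. So they
lie in a hyperbolic ball of bounded radius. Since $f$ is subexponential,
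$$\#E\le C\,m(C\log\la)=\la^{o(1)}.$$
The ball $B$ contains an $R/\la$-separated set with at least $c\la^Q$ points, and (ii)
follows.
\end{proof}

The action of $\Ga$ on $Z$ is uniformly quasi-M\"obius, has no global fixed point, and
is proper and cocompact on triples of distinct points. These properties persist under a
quasisymmetric change of metric. For such an action on a compact, doubling, uniformly
perfect space $Z$, we use the following results.
\begin{itemize}
\item[(R1)] The one-point compactification of a weak tangent $(W,p)$, with a metric
comparable to $|ww'|/((1+|pw|)(1+|pw'|))$, is quasi-M\"obius equivalent to $Z$
\cite[sect.~2, 5]{BK1}.
\item[(R2)] If $Z$ is Ahlfors $n$-regular and has topological dimension $n\ge1$, then
the action is conjugate to a M\"obius action on $S^n$ \cite[Theorem~1.1]{BK1}.
\item[(R3)] If $Z$ is Ahlfors $Q$-regular and $Q=\Cdim Z>1$, then $Z$ is a Loewner
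space \cite{BK2}. Hence it satisfies a Poincar\'e inequality \cite{HK}.
\end{itemize}
We also use two results on a compact Ahlfors $n$-regular space $Z$ with a Poincar\'e
inequality.
\begin{itemize}
\item[(R4)] There is a {\it chart}: a set $A\sub Z$ of positive measure and a Lipschitz
map $\psi:Z\to\R^k$ with respect to which every Lipschitz function has a unique
differential at almost every point of $A$ \cite{Ch}.
\item[(R5)] The dimension $k$ of a chart is at most $n$. If $k=n$, then some weak
tangent of $Z$ is bi-Lipschitz to $\R^n$ \cite{Da}.
\end{itemize}

\begin{proof}[End of the proof of Theorem~\ref{Thm:main}]
By (i), the image of a $d_*$-ball of radius $R$ is covered by $C\la^n$ balls of radius
$R/\la$. Together with (ii), this gives $Q\le n$. Hence $Q=n$.

Compactify $(W,d_*)$ by the formula in (R1). The resulting space $\widehat W$ is
Ahlfors $n$-regular, as one checks directly for the measure
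$(1+d_*(p,\cdot))^{-2n}\nu$. On $W$ its metric is locally bi-Lipschitz to $d_*$. Since
$d_*$ is quasisymmetric to the metric of $W$, (R1) shows that $\widehat W$ is
quasi-M\"obius equivalent to $Z$. Both spaces are bounded, so they are quasisymmetric.
We identify $Z$ with $\widehat W$. Thus the conformal dimension of $Z$ is attained.

We claim that the topological dimension of $Z$ is $n$. It is at most the Hausdorff
dimension $n$. If it were $0$, then $\Ga$ would be virtually free and $Q$ would be $0$.
This settles the case $n=1$.

Let $n\ge2$. By (R3) and (R4), there is a chart $\psi:Z\to\R^k$. The map $\phi$ is
locally Lipschitz on $W$, so it is differentiable at some point $w\in W$. That is,
$$\phi(w')=\phi(w)+D\phi\,(\psi(w')-\psi(w))+o(d_*(w,w'))$$
for a linear map $D\phi:\R^k\to\R^{n+1}$. Fix $\la$. For small $R$, the image of the
$d_*$-ball of radius $R$ about $w$ is then covered by $C\la^k$ balls of radius
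$R/\la$, where $C$ does not depend on $\la$. By (ii), $k\ge n$. By (R5), some weak
tangent of $Z$ is bi-Lipschitz to $\R^n$. By (R1), $Z$ is homeomorphic to $S^n$. This
proves the claim.

By (R2), the action of $\Ga$ on $Z$ is conjugate to a M\"obius action on $S^n$. This
action is proper and cocompact on triples. Hence its extension to $\hyp^{n+1}$ is a
proper and cocompact action by isometries. So (c) implies (d).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:examples}]
(1) Apply Theorem~\ref{Thm:main} to a cocompact lattice in the isometry group of $X$.
For the hyperbolic space $X$ over $\mathbb K$ one has
$\Cdim\di X=\dim X+\dim_\R\mathbb K-2$ \cite{Pa1}. This equals $\dim\di X$ only when
$\mathbb K=\R$, so the second alternative of (d) means that $X=\hyp^{n+1}$. The values
for the complex and the quaternionic plane are $4$ and $10$.

(2) If $\Cdim\di\Ga<1$, then $\di\Ga$ is totally disconnected, and $\Ga$ is virtually
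free. Conversely, virtually free groups have conformal dimension $0$. The groups acting
properly and cocompactly on $\hyp^2$ are virtually closed surface groups. Now take
$n=1$.

(3) Let $n=\dim X-\rank X$. The space $\hyp^{n+1}$ embeds quasi-isometrically into $X$
\cite{BF}. Compose this embedding with the one in (a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:helps}]
Let $\Ga$ be the graph product of five copies of $\mathbb Z/3$ over a pentagon. By
\cite{Bo}, $\Ga$ is hyperbolic, its boundary is the Menger curve, and
$$\Cdim\di\Ga=1+\frac{\log2}{\operatorname{arcosh}(3/2)}<2.$$
So $\Ga$ embeds quasi-isometrically into $\hyp^3\times\R^d$ for some $d$. On the other
hand, $\di\Ga$ contains the graph $K_{3,3}$. Hence the obstructor dimension of $\Ga$ is
at least $4$, and by \cite{BKK} the group $\Ga$ has no coarse embedding into a
uniformly contractible $3$-manifold such as $\hyp^3$.
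\end{proof}

\end{document}
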